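\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\L}{\mathbb{L}}
\newcommand{\vc}[1]{{\boldsymbol #1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathsf{sd}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{theirthm}{Theorem}
\renewcommand{\thetheirthm}{\Alph{theirthm}}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\title{The droplet law for directed polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At low temperatures, two independent samples of a directed polymer should intersect all along their length, unless the environment happens to offer two separate routes of nearly equal free energy. The droplet theory of Fisher and Huse predicts that the probability of this exception is inversely proportional to the size of the free energy fluctuations. We prove this prediction, up to constant factors, for separations of macroscopic length. The result holds for a Gaussian environment in every dimension, at every temperature below the critical one, and for every large polymer length $N$. It follows that a typical sample intersects one distinguished path in every time interval of length $N^{1-\theta}$, for some $\theta>0$. The key step is an inequality that bounds the probability of separation in terms of the lower tail of the free energy.
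\end{abstract}

\maketitle

\section{Introduction}

A disordered system at low temperature tends to stay near one favorable configuration. Occasionally, however, the disorder provides a second configuration that is far from the first and almost equally favorable. The \emph{droplet theory} of Fisher and Huse predicts how often this happens: if the free energy of a region fluctuates on a scale $s$, then the region supports a thermally active excitation with probability of order $1/s$. These rare excitations are believed to govern the correlations of the low temperature phase, and they set the limits of localization.

This paper concerns \emph{directed polymers in random environment} \cite{HH}, for which the prediction was formulated in \cite{FH,HF}; see also \cite{Me}. Here an excitation is a long stretch of time during which two samples of the polymer do not meet. Our main result, Theorem \ref{main}, determines the order of the probability of a macroscopic excitation. It also answers a question of Bates \cite{B} about localization on scales finer than linear.

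\subsection{The model: Gaussian directed polymers on $\Z^d$}
Let $P$ be the law of simple random walk $\sigma$ on $\Z^d$ started at $0$. Let $(g(t,x))_{t\in\Z,x\in\Z^d}$ be i.i.d.\ standard normal \emph{weights} with law $\P$. The polymer measure at inverse temperature $\beta>0$ is
\[
\mu_N(\mathrm d\sigma)=\frac1{Z_N}\exp\Big(\beta\sum_{i=1}^Ng(i,\sigma_i)\Big)P(\mathrm d\sigma),
\]
where $Z_N$ is the normalizing constant.

\begin{theirthm}[\cite{C,CY}]
The limit $p=p(\beta)=\lim_N N^{-1}\E\log Z_N$ exists and equals $\sup_NN^{-1}\E\log Z_N$. There is $\beta_{\rm c}\in[0,\infty)$ such that $p=\beta^2/2$ for $\beta\le\beta_{\rm c}$, and $p<\beta^2/2$ for $\beta>\beta_{\rm c}$.
\end{theirthm}

In dimensions $1$ and $2$ one has $\beta_{\rm c}=0$ \cite{CV,L}. We will compare two quantities. The first is the size of the free energy fluctuations,
\[
\sd_N=\sqrt{\operatorname{Var}(\log Z_N)}.
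\]
The second is the \emph{longest gap} $\Gamma(\sigma^1,\sigma^2)$, the largest number of consecutive times $i\in\{1,\dots,N\}$ at which $\sigma^1_i\ne\sigma^2_i$.

\subsection{Background}
Localization was first proved for the endpoint \cite{CH,CSY,BC1}, and later for the overlap of entire paths \cite{Ch,BC2}. The following result locates that overlap along the path.

\begin{theirthm}[\cite{B}]\label{bates}
Suppose $p$ is differentiable at $\beta$ and $p'(\beta)<\beta$. For each $\eps>0$ there are $J$ and $\delta>0$ such that, for large $N$ and with $\P$-probability at least $1-\eps$, some paths $\sigma^1,\dots,\sigma^J$ have the following property. With $\mu_N$-probability at least $1-\eps$, one of these paths agrees with $\sigma$ at a fraction $\delta$ of the times in every interval of length at least $\eps N$.
\end{theirthm}

Theorem \ref{bates} gives no rate, and \cite{B} asks what happens on shorter intervals. Sharper information is available in the plane. Das and Zhu \cite{DZ} prove localization at intermediate times for the continuum polymer, and Ganguly and Hammond \cite{GH} estimate the probability of distant near-maximizers in Brownian last passage percolation. Both works use integrability. Dembin, Elboim and Peled \cite{DEP} prove coalescence with a polynomial rate in planar first passage percolation, under an assumption on the limit shape. The classical lower bounds on fluctuations \cite{NP,Pi} are also planar.

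\subsection{Main result}

\begin{thm}\label{main}
Let $d\ge1$ and $\beta>\beta_{\rm c}$. There are positive constants $c,C,\eps_0$ such that for all large $N$ we have $\sd_N\ge N^c$,
\begin{equation}\label{upper}
\E\mu_N^{\otimes2}(\Gamma\ge\ell)\le\frac{C(N/\ell)^C}{\sd_N}\qquad\text{for all }1\le\ell\le N,
\end{equation}
and
\begin{equation}\label{lower}
\E\mu_N^{\otimes2}(\Gamma\ge\eps_0N)\ge\frac{c}{\sd_N}.
\end{equation}
\end{thm}

Thus, for every fixed $\eps\le\eps_0$,
\[
\E\mu_N^{\otimes2}(\Gamma\ge\eps N)\asymp\frac1{\sd_N}.
\]
In particular, the exponent governing the failure of full-path localization equals the Kardar--Parisi--Zhang fluctuation exponent $\chi$ whenever either exists. Taking $\ell=N^{1-\theta}$ in \eqref{upper} and using Markov's inequality gives the following.

\begin{cor}\label{cor}
Let $d\ge1$ and $\beta>\beta_{\rm c}$. There is $\theta>0$ such that for large $N$, with $\P$-probability at least $1-N^{-\theta}$, a single path $\sigma^1$ satisfies
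\[
\mu_N\big(\sigma\text{ meets }\sigma^1\text{ in every interval of length at least }N^{1-\theta}\big)\ge1-N^{-\theta}.
\]
\end{cor}

\begin{remark}
We make no assumption on the differentiability of $p$, the limit shape, or the existence of exponents. On the other hand, we do not find the best $\theta$; droplet theory suggests that the longest gap is typically of order $N^{1/(1+\chi)}$. Also, Corollary \ref{cor} asserts an intersection in each interval rather than a positive fraction of intersections, so it does not contain Theorem \ref{bates}.
\end{remark}

\subsection{Outline of proof}
For \eqref{upper}, we condition on one sample and lower the weights seen by its competitors. Log-concavity shows that if all paths can be lowered by $x$ with probability $e^{-S}$, then a competitor comes close with probability at most about $S/x$ (Lemma \ref{wegner}). For \eqref{lower}, we raise the weights in a distant region and use log-concavity in the opposite direction. Both arguments are in Section \ref{sec2}. They rest on Theorem \ref{scaling}, which says that a single polynomially growing scale governs all fluctuations.

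Section \ref{sec3} reduces Theorem \ref{scaling} to a growth criterion, Theorem \ref{growth}: one upward deviation of moderate probability forces the fluctuations to grow by a large factor. Section \ref{sec4} proves some a priori bounds, and Section \ref{sec5} proves the criterion. The idea there is to plant the deviation at one of many times along the polymer. If the fluctuations did not grow, the planting time could be recognized, and the resulting events would have total probability greater than one.

Several ingredients have antecedents. The comparison of random and nonrandom fluctuations by cutting optimal paths follows Alexander \cite{A} and Tessera \cite{T}. Coarse-grained fractional moments come from \cite{CV,L}. The use of many trials to exploit a rare gain, in Section \ref{sec4}, follows an idea of Junk and Lacoin \cite{JL}. Our use of Ehrhard's inequality for lower tails is as in \cite{PV}, and the planting in Section \ref{sec5} is a modification argument in the tradition of \cite{BK}.

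\section{Reduction to scaling estimates}\label{sec2}

Fix $d$ and $\beta>\beta_{\rm c}$. The constants $c,C>0$ depend only on these and may change from line to line. Time scales such as $T/A$ or $\eps N$ are rounded to even integers without comment.

Let $\L=\{(t,x)\in\Z\times\Z^d:t+x_1+\dots+x_d\text{ is even}\}$. For $\vc y=(t,x)$ write $|\vc y|=t$ and $\|\vc y\|=\|x\|=\max_i|x_i|$. We identify paths with their graphs in $\L$. Give a path the mass $\prod(2d)^{-1}e^{\beta g(\vc z)-p}$, where the product is over all its points $\vc z$ but the first. The \emph{value} of a set of paths is the logarithm of its total mass. Let $G(\vc a,\vc b)$ be the value of the paths from $\vc a$ to $\vc b$, and $F(\vc a)$ the value of the paths from $\vc a$ to time $N$. Put $G(\vc y)=G(0,\vc y)$ and $F=F(0)=\log Z_N-pN$. Then $G$ is superadditive, and $\E G(\vc y)\le0$. Define
\[
D(\vc y)=\E[G(\vc y)_-],\qquad s(T)=\max\{D(t,0):t\le T\text{ even}\}.
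\]
The \emph{deficit} $D$ is subadditive and invariant under lattice symmetries. It is at most $C|\vc y|$ if $\vc y$ can be reached from $0$, and infinite otherwise. In particular $s(kT)\le2k\,s(T)$ for integers $k\ge1$.

We use three classical facts about finitely many independent Gaussians.
\begin{itemize}
\item \emph{Harris \cite{Ha}.} Two nonincreasing functions are positively correlated.
\item \emph{Pr\'ekopa \cite{Pr}.} Marginals of log-concave functions are log-concave.
\item \emph{Ehrhard \cite{E}.} A convex function $X$ has the law of $\psi(\xi)$, where $\xi$ is standard normal and $\psi$ is convex and nondecreasing.
\end{itemize}
We call $\psi$ the \emph{quantile function} of $X$, and write $\psi_{\vc y}$ for that of $G(\vc y)$. Suppose $\E X\le0$, and let $D=\E X_-$. Then $\psi(0)\le0$ and
\begin{equation}\label{lowtail}
\psi(\xi)\ge\psi(0)-(\psi(1)-\psi(0))\,\xi_-,
\end{equation}
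so that $D\le1.4|\psi(0)|+0.4\psi(1)$. By convexity it follows, for $a,k\ge1$ and $u>0$, that
\begin{align}
\psi(2a)\le u&\implies\psi(a)\le u-D/4,\label{interp}\\
\psi(a)\ge u&\implies\psi((2k+1)a)\ge k\max(u,D).\label{extrap}
\end{align}

Let $\rho_T(r)=\min\{D(\vc y):|\vc y|\le2T,\ \|\vc y\|\ge r\}$. Given a width $w(T)$, let
\[
V_T=\max\big\{G(\vc a,\vc b)+\tfrac18\rho_T(\|\vc b-\vc a\|)\big\},
\]
where the maximum is over pairs joined by a path, with $0\le|\vc a|\le T$, $\|\vc a\|\le w(T)$ and $|\vc b-\vc a|\le T$.

\begin{thm}\label{scaling}
There are $\gamma\in(0,1]$ and a nondecreasing function $w(T)\to\infty$ such that for all large even $T$, all $k,x\ge1$ and all $r\ge0$:
\begin{enumerate}
\item[(S1)] $ck^cs(T)\le s(kT)\le Ck^{3/5}s(T)$, and $w(kT)\le Ck^Cw(T)$.
\item[(S2)] $D(T,y)\le Cs(T)$ if $(T,y)\in\L$ and $\|y\|\le w(T)$. Moreover,
\[\rho_T(r)\ge cs(T)(r/w(T))^\gamma-Cs(T).\]
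\item[(S3)] $\P(V_T\ge Cs(T)x)\le Ce^{-x}$.
\item[(S4)] $\P(G(T,0)\ge s(T))\ge c$.
\end{enumerate}
\end{thm}

In the rest of this section we deduce Theorem \ref{main}. Write $s=s(N)$ and $w=w(N)$. By (S1), $s\ge cN^c$, so errors of order $\log N$ are negligible next to $s$. Let $\mathsf K$ be the least $K\ge1$ such that $|F|\le Ks$ and, whenever $0\le|\vc a|\le N$,
\begin{equation}\label{bdry}
G(\vc a)\le Ks-cs(\|\vc a\|/w)^\gamma,\qquad F(\vc a)\le Ks+Cs\log(1+\|\vc a\|/w).
\end{equation}
By (S2), (S3), a union bound over translates, and \eqref{lowtail}, we have $\P(\mathsf K>x)\le Ce^{-cx}$. Also $\E F\le0$, while $\P(F\ge s/2)\ge c$ by (S4). Hence $\sd_N\asymp s$, and it suffices to prove \eqref{upper} and \eqref{lower} with $s$ in place of $\sd_N$.

\subsection{The upper bound}
The next lemma is the key inequality. It holds at every temperature.

\begin{lemma}\label{wegner}
Let $I\subset\{1,\dots,N\}$, and let $\mathsf F$ be the conditional distribution function of $F$ given the weights at times outside $I$. Let $\mathcal E$ be an independent exponential variable of mean one. For every $x>0$,
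\[
\E\mu_N^{\otimes2}(\sigma^1_i\neq\sigma^2_i\text{ for all }i\in I)\le\frac1x\,\E\big[1-\log\mathsf F(F-\log\mathcal E-x)\big].
\]
\end{lemma}

\begin{proof}
Put $Z=e^F$ and $\tau=\mathcal E/Z$, and sample $\sigma$ from $\mu_N$. Let $Z_\sigma$ be the mass of the paths that avoid $\sigma$ at all times in $I$. The left side equals $\E[Z_\sigma/Z]=\E[\tau Z_\sigma]$.

The joint density of $(g,\sigma,\tau)$ is the mass of $\sigma$ times $e^{-\tau Z}$. Condition on $\sigma$, on $\tau$, on the weights along $\sigma$, and on the weights at times outside $I$. The remaining weights then have density proportional to $e^{-\tau Z}$ with respect to their Gaussian law $\P'$. Define
\[
\Phi(r)=\log\E'\exp\big(-\tau(Z-Z_\sigma)-\tau e^rZ_\sigma\big).
\]
The exponent is jointly concave in $(r,g)$, so $\Phi$ is concave by Pr\'ekopa's theorem. The conditional mean of $\tau Z_\sigma$ is therefore $-\Phi'(0)\le(\Phi(0)-\Phi(x))/x$. By Harris's inequality,
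\[
e^{\Phi(x)-\Phi(0)}\ge\E'e^{-\tau(e^x-1)Z_\sigma}\ge e^{-1}\P'(Z_\sigma\le e^{-x}/\tau).
\]
Now $Z_\sigma\le Z$, and $Z_\sigma$ does not involve the weights on $\sigma$ at times in $I$. So the last probability is at least $\mathsf F(-\log\tau-x)$.
\end{proof}

\begin{lemma}\label{lowering}
Let $I=(t_0,t_0+\ell]\subset(0,N]$ with $t_0,\ell$ even. Suppose that for some $K\ge1$, the first bound in \eqref{bdry} holds at time $t_0$ and the second at time $t_0+\ell$. Then $-\log\mathsf F(-3Ks)\le(CKN/\ell)^C$.
\end{lemma}

\begin{proof}
Let $n=\lceil(C'KN/\ell)^5\rceil$, with $C'$ a large constant. If $\ell/n$ is below a large constant, then $N\le(CKN/\ell)^6$. In that case it suffices to require that all reachable weights at times in $I$ be less than $-CKN^2$. Otherwise, split $I$ into $n$ blocks with even lengths in $[T,2T]$, where $T\asymp\ell/n$. Write $\bar s=s(T)$ and $\bar w=w(T)$.

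Let $T'=T/A$, and let $z$ range over a grid of even points with mesh about $w(T')$. Define
\[
X_{j,z}=\max\big\{G(\vc a,\vc b)+\eta\bar s(\|\vc b-\vc a\|/\bar w)^\gamma\big\},
\]
where $\vc a$ is at the start of block $j$ and within distance $w(T')$ of $z$, and $\vc b$ is at the end of the block. We claim that $A$ and $\eta>0$ can be fixed so that for some $\delta>0$,
\begin{equation}\label{block}
\P(X_{j,z}\le-\delta\bar s)\ge\delta,\qquad\P(X_{j,z}>x\bar s)\le Ce^{-cx}.
\end{equation}
For $\eta$ at most a small constant, the second bound follows from (S2) and (S3). Using \eqref{lowtail} we also get $\E X_{j,z}^2\le C\bar s^2$. When $\eta=0$, we may prepend to the maximizing pair an independent connection of duration $T'$ from $z$. Since $\E\log Z_t\le pt$, (S2) then gives $\E X_{j,z}\le Cs(T')$. By convexity in $\eta$, in general $\E X_{j,z}\le Cs(T')+C\eta\bar s$. On the other hand, $\E(X_{j,z})_+\ge c\bar s$ by (S4). So for large $A$ and small $\eta$ we have $\E(X_{j,z})_-\ge c\bar s/2$, and the Paley--Zygmund inequality gives \eqref{block}.

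Let $q=nN/\ell$ and $\kappa=q^{-C''}$, with $C''$ a large constant. Consider the event that
\[
X_{j,z}\le-\delta\bar s+\kappa\bar s(\|z\|/\bar w)^\gamma\qquad\text{for all }j,z.
\]
By Harris's inequality and \eqref{block}, its probability is at least $\exp(-Cn\kappa^{-d/\gamma})$. Assume it occurs. Given positions $x_0,\dots,x_n$ at the ends of the blocks, put
\[
\Pi_0=(\|x_0\|/\bar w)^\gamma,\qquad\Pi=\sum_j(\|x_j-x_{j-1}\|/\bar w)^\gamma.
\]
By subadditivity of $r\mapsto r^\gamma$ and \eqref{bdry}, the paths through these positions have value at most
\[
2Ks-n\delta\bar s+n\kappa\bar s(1+\Pi_0+\Pi)-\eta\bar s\Pi-cs(\bar w/w)^\gamma\Pi_0+Cs\log(1+\Pi_0+\Pi).
\]
By (S1), both $\eta\bar s$ and $cs(\bar w/w)^\gamma$ are at least $q^{-C}s$. For large $C''$, the display is thus at most $2Ks+Cs\log q-n\delta\bar s/2$. There are at most $(2N+1)^d(4T+1)^{dn}$ choices of positions, so
\[
F\le2Ks+Cs\log q-n\delta\bar s/4.
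\]
Finally, $n\bar s\ge cn^{2/5}(\ell/N)^{3/5}s$ by (S1). For large $C'$ this gives $F\le-3Ks$.
\end{proof}

\begin{proof}[Proof of \eqref{upper}]
The bound is trivial for $\ell\le20$. Otherwise, a gap of length $\ell$ contains one of $CN/\ell$ fixed intervals with even endpoints and length at least $\ell/4$. For each of these, apply Lemma \ref{wegner} with $x=s$, and then Lemma \ref{lowering} with $K=\mathsf K+(\log\mathcal E)_+$. All moments of this $K$ are bounded uniformly in $N$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of \eqref{lower}]
Let $\sigma$ be a sample from $\mu_N$, and put $f(i)=G(\sigma_i)$. With probability tending to one, every pair of its points has $\mu_N$-probability at least $N^{-C}$. In that case, superadditivity gives
\begin{equation}\label{sample}
|G(\sigma_i,\sigma_j)-f(j)+f(i)|\le C\log N,\qquad f(i)+F(\sigma_i)\ge F-C\log N
\end{equation}
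for all $i\le j$. Using \eqref{bdry}, fix $K\ge1$ so that with probability at least $0.95$ we have \eqref{sample}, $|f|\le Ks$, and $\max_i\|\sigma_i\|\le Kw$.

\smallskip\noindent\emph{Step 1: short segments.}
Let $r$ be the largest even integer not exceeding $w(N/3)/4$, so that $r\ge cw$. If $k$ is an integer and $kT\le N$, subadditivity gives $\rho_T(r)\ge\rho_N(kr)/k$. Taking for $k$ a large constant, we obtain from (S2) a constant $\delta>0$ with $\rho_T(r)\ge16\delta s$ for all $T\le N/k$.

Let $\mathcal C_\eps$ be the following event: whenever $0\le|\vc a|\le N$, $\|\vc a\|\le2Kw$ and $|\vc b-\vc a|\le3\eps N$,
\[
G(\vc a,\vc b)\le\delta s/100,\qquad\text{and}\qquad G(\vc a,\vc b)\le-\delta s\ \text{ if }\|\vc b-\vc a\|\ge r.
\]
This is a convex set of environments. Apply (S3) at scale $3\eps N$ to $\eps^{-C}$ translates, and note that $s(3\eps N)\le C\eps^cs$. It follows that $\liminf_N\P(\mathcal C_\eps)\to1$ as $\eps\to0$. By cutting a path when it first reaches distance $r$, we see that on $\mathcal C_\eps$:
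\begin{equation}\label{dart}
\begin{minipage}{0.82\textwidth}
if $\|\vc a\|\le Kw$ and $|\vc b-\vc a|\le3\eps N$, then the paths from $\vc a$ to $\vc b$ that reach distance $r$ from $\vc a$ have value at most $-0.9\delta s$.
\end{minipage}
\end{equation}

\smallskip\noindent\emph{Step 2: a quiet block.}
Fix a small $\eps$, put $\ell=\eps N$, and take consecutive blocks of length $3\ell$ in $[N/3,2N/3]$. With probability at least $0.9$, the properties above and $\mathcal C_\eps$ all hold. Then every increment of $f$ within a block is at most $\delta s/50$. Since $|f|\le Ks$ and $\eps$ is small, at least nine tenths of the blocks have increment at least $-\delta s/4$. In such a block, $G(\sigma_i,\sigma_j)\ge-\delta s/2$ for all $i\le j$, and so $\sigma$ moves less than $r$. Some deterministic block has this property with probability at least $0.8$. By symmetry, with probability at least $0.4$ the path also starts this block in $\{x_1\le0\}$.

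Let $(t_1,t_1+\ell]$ be the middle third of this block, and set
\[
\mathcal R=\{(t,x):t_1<t\le t_1+\ell,\ x_1\ge2r\}.
\]
Let $G^\circ$ be the analogue of $G$ for paths avoiding $\mathcal R$. Let $\mathcal P$ be the set of paths which, throughout the block, stay in $\{x_1<r,\ \|x\|\le Kw\}$ and satisfy $G^\circ(\sigma_i,\sigma_j)\ge-0.6\delta s$. Its value $Y$ depends only on the weights outside $\mathcal R$. By \eqref{dart} we have $\E\mu_N(\mathcal P)\ge0.4$, and so $\P(F\le Y+2)\ge0.25$.

Let $\vc h=(t_1,3r,0,\dots,0)$ and $\vc h'=\vc h+(\ell,0)$. By (S2), with probability at least $0.2$ we have simultaneously
\[
F\le Y+2,\qquad|F|\le Cs,\qquad G(\vc h)+F(\vc h')\ge-Cs.
\]
Write $\P^\circ$ for conditional probability given the weights outside $\mathcal R$. Let $\mathcal G$ be the event that the last display has $\P^\circ$-probability at least $0.1$, so that $\P(\mathcal G)\ge0.1$. On $\mathcal G$ we have $|Y|\le Cs$ and $G(\vc h)+F(\vc h')\ge-Cs$, and the paths avoiding $\mathcal R$ have value at most $Y+2$. Indeed, none of these quantities involves $\mathcal R$.

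\smallskip\noindent\emph{Step 3: a competitor.}
Let $X$ be the value of the paths that visit $\mathcal R$. Let $X'$ be the value of the paths from $\vc h$ to $\vc h'$ that stay at distance less than $r$ from $\vc h$; it depends only on the weights in $\mathcal R$. By (S4) and \eqref{dart}, $\P(X'\ge s(\ell)/2)\ge c$ if $\eps$ was chosen small. By \eqref{extrap}, $X'$ exceeds any given multiple of $s$ with probability bounded below. Since $X\ge G(\vc h)+X'+F(\vc h')$, there is $c_1\in(0,0.1)$ such that on $\mathcal G$,
\[
\P^\circ(X\le Y+2)\ge0.1,\qquad\P^\circ(X>Y+4)\ge c_1.
\]
Choose $K'$ large and $\eps_0<\eps/2$ small, so that the event $\{F\le K's\}\cap\mathcal C_{\eps_0}$ fails with probability at most $c_1/100$. On a subset of $\mathcal G$ of probability at least $0.05$, it fails with $\P^\circ$-probability at most $c_1/2$.

On this subset consider $\Xi(y)=\log\P^\circ(X\le y,\ \mathcal C_{\eps_0})$, which is concave by Pr\'ekopa's theorem. We have $e^{\Xi(Y+3)}\ge0.05$ and $\Xi(K's)-\Xi(Y+4)\ge c_1/2$. Concavity gives $\Xi(Y+4)-\Xi(Y+3)\ge c/s$, and hence
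\[
\P^\circ(Y+3<X\le Y+4,\ \mathcal C_{\eps_0})\ge c/s.
\]
On this last event, with $\mu_N^{\otimes2}$-probability at least $e^{-10}$, $\sigma^1$ lies in $\mathcal P$ and $\sigma^2$ visits $\mathcal R$. If moreover $\Gamma<\eps_0N$, then $\sigma^2$ visits $\mathcal R$ between two points of $\sigma^1$ that lie in the block and are at most $3\eps_0N$ apart in time. By \eqref{dart} and the definition of $\mathcal P$, this has probability at most $N^2e^{-0.3\delta s}=o(1)$. Thus \eqref{lower} follows.
\end{proof}

\section{Reduction to a growth criterion}\label{sec3}

We now derive Theorem \ref{scaling} from the following two statements. They are proved in Sections \ref{sec5} and \ref{sec4}, respectively.

\begin{thm}\label{growth}
For every integer $M\ge1$ there is $a_0$ such that the following holds for all $a\ge a_0$ and $v>0$. If $D(\vc y)\le v$ and $\psi_{\vc y}(a)\ge31v$, then $s(|\vc y|e^{100a^2})>Mv$.
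\end{thm}

\begin{prop}\label{apriori}
Let $U_L$ be either $\max_{|\vc y|\le L}G(\vc y)$ or $\max_{|\vc y|\le L}G(-\vc y,0)$.
\begin{enumerate}
\item[(a)] For even $L$, $x>0$ and $n\ge1$,
\[\P(U_L\ge x)\le s(L)/x,\qquad\P\big(U_L\ge10s((n+1)L)\big)\le1/n.\]
\item[(b)] $s(T)\le CT^{3/5}$, and $s(T)/\log T\to\infty$.
\end{enumerate}
\end{prop}

Part (a) implies
\begin{equation}\label{markov}
\psi_{\vc y}(a)\le s(T)/\P(\xi\ge a)\qquad\text{whenever }|\vc y|\le T.
\end{equation}

We first build cells within which endpoints can be moved cheaply. Put $R=10^4d$. Consider pairs $(T,u)$ with $T$ even and larger than a large constant, and with $u\ge s(T)$. Define
\begin{gather*}
w(T,u)=\max\{\|\vc y\|:|\vc y|\le T,\ D(\vc y)\le30u\},\qquad\vc p=(2\lceil T/20\rceil,0),\\
\mathcal B=\{(t,x)\in\L:-T/40\le t\le T/40,\ \|x\|\le w(T,u)/R\}.
\end{gather*}
Call $(T,u)$ \emph{regular} if $D(\vc p+\vc z)\le u$ for all $\vc z\in\mathcal B$. This always holds when $u\ge CT$. Fix a rectangular grid $\Lambda\subset\L$, with even meshes comparable to the sides of $\mathcal B$, such that $\Lambda+\mathcal B=\L$. The translates of $\mathcal B$ by $\Lambda$ are the \emph{cells}.

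\begin{lemma}\label{cells}
Let $(T,u)$ be regular, let $\vc a_0,\vc b_0\in\Lambda$, and put $\vc z=\vc b_0-\vc a_0+2\vc p$. With $\vc a$ ranging over $\vc a_0+\mathcal B$ and $\vc b$ over $\vc b_0+\mathcal B$, we have for every real $r$
\[
\P\big(\max G(\vc a,\vc b)\ge r+4u\big)\le4\,\P(G(\vc z)\ge r),\qquad D(\vc b-\vc a+4\vc p)\le D(\vc z)+2u.
\]
\end{lemma}

\begin{proof}
Among the pairs with $G(\vc a,\vc b)\ge r+4u$, take one for which $|\vc b|$ is least. The later weights are independent of this choice, so $G(\vc b,\vc b_0+\vc p)\ge-2u$ with conditional probability at least $1/2$. Next, among the $\vc a$ with $G(\vc a,\vc b_0+\vc p)\ge r+2u$, take one for which $|\vc a|$ is greatest, and extend back to $\vc a_0-\vc p$ in the same way. This proves the first claim. The second is subadditivity.
\end{proof}

\begin{lemma}\label{step}
There is a constant $C_1$ with the following property. Let $(T,u)$ be regular, $T'\ge T$ and $L\ge1$. Suppose $s(T')\le Lu$, $C_1\log T'\le u$, and
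\begin{equation}\label{nohub}
\psi_{\vc z}\big(C_1\sqrt{\log(2LT'/T)}\big)\le u\qquad\text{whenever }|\vc z|\le2T'.
\end{equation}
Then the following hold.
\begin{enumerate}
\item[(i)] $w(T',Lu)\le C_1(L+T'/T)\,w(T,u)$.
\item[(ii)] If $T'=kt$, with $k$ an integer and $t\ge2T$ even, then $D(t,0)\le80u+16s(kt)/k$.
\item[(iii)] If $L=R$, $T'\ge100dT$ and $10s(T')\le Ru$, then $(T',Ru)$ is regular.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $w=w(T,u)$ and $n=\lceil132L+25T'/T\rceil$. The region $\{0\le t\le T',\ \|x\|\le2nw\}$ meets at most $(CLT'/T)^{d+1}$ cells. By \eqref{nohub}, \eqref{interp}, Lemma \ref{cells} and a union bound, with probability at least $0.9$ all $\vc a,\vc b$ in this region satisfy
\begin{equation}\label{typ}
D(\vc b-\vc a+4\vc p)\le22u-4G(\vc a,\vc b).
\end{equation}
Let $|\vc y|\le T'$ and $D(\vc y)\le30Lu$. By Markov's inequality and Proposition \ref{apriori}(a), some environment satisfies \eqref{typ} together with $G(\vc y)\ge-4D(\vc y)$ and $\max_{|\vc a|\ge0}G(\vc a,\vc y)\le10Lu$. Fix such an environment.

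Since $u\ge C_1\log T'$, there is a path $\pi$ from $0$ to $\vc y$ each pair of whose points has probability at least $e^{-u}$ under the point-to-point polymer measure. Put $f(i)=G(\pi_i)$. Then $f\ge-131Lu$, and $G(\pi_i,\pi_j)\ge f(j)-f(i)-u$. So for points of $\pi$ in the region,
\begin{equation}\label{piece}
D(\pi_j-\pi_i+4\vc p)\le26u-4(f(j)-f(i)),\qquad\text{and hence}\qquad f(j)-f(i)\le7u.
\end{equation}

Cut $\pi$ into pieces, ending a piece as soon as its duration reaches $T/2$ or its displacement exceeds $w$. The first $n$ pieces lie in the region. We have $4|\vc p|\le T/2$. So by \eqref{piece} and the definition of $w$, a piece of the second kind decreases $f$ by at least $u$. There are at most $3T'/T$ pieces of the first kind. If $n$ pieces were completed, $f$ would drop below $-131Lu$. Hence all of $\pi$ lies in the region. This proves (i), and shows that \eqref{piece} holds along the whole path.

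For (ii), take $\vc y=(kt,0)$, and cut $\pi$ into at least $2k$ pieces of duration $t/2-4|\vc p|$ and a remainder. On some piece, $f$ changes by at least $-(4s(kt)+7u)/2k$. By \eqref{piece}, some displacement of duration $t/2$ then has deficit at most $40u+8s(kt)/k$. Add its mirror image.

For (iii), choose $\vc y$ with first spatial coordinate $w'=w(T',Ru)$, and let $k=\lfloor w'/R\rfloor$. If $k\ge1$, cut $\pi$ when this coordinate first reaches $k,2k,\dots,Rk$. Over the resulting $R$ pieces, the nonnegative quantities $7u-(\text{increment of }f)$ sum to at most $128Ru$. So some piece has duration at most $3T'/R$ and increment at least $-377u$. Apply \eqref{piece} to its initial parts. For every $0\le j\le k$, we obtain a displacement with first coordinate $j$, duration at most $3T'/R+T/2$, and deficit at most $1600u$. Adding its reflection in the other coordinates gives the spatial displacement $(2j,0,\dots,0)$.

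Do this in each coordinate direction, and add at most $d$ single steps. In this way we reach every $x$ with $\|x\|\le w'/R$, in time at most $T'/40$ and with deficit at most $Ru/2$. (If $k=0$, no step is needed.) A final displacement $(t,0)$ adjusts the duration and costs at most $s(T')\le Ru/10$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scaling}]
In Steps 1 and 2, the hypothesis $C_1\log T'\le u$ of Lemma \ref{step} follows from Proposition \ref{apriori}(b), provided the initial scale is large.

\smallskip\noindent\emph{Step 1: polynomial growth.}
Let $C_2\ge10$ be a large constant. Take $T_0$ large, and $u_0\ge C_2s(T_0)$ so large that $(T_0,u_0)$ is regular. Put $u_i=R^iu_0$. Let $T_i$ be the largest even $T'$ satisfying both of the following:
\begin{enumerate}
\item[(a)] $C_2s(T')\le u_i$;
\item[(b)] \eqref{nohub} holds with $(T,u)=(T_{i-1},u_{i-1})$ and $L=R$.
\end{enumerate}
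The choice $T'=100dT_{i-1}$ satisfies (a) by subadditivity. It satisfies (b) by \eqref{markov}, if $C_2$ is large. So $T_i\ge100dT_{i-1}$, and by Lemma \ref{step}(iii) every $(T_i,u_i)$ is regular.

Fix $r$ with $R^r\ge160C_2$, and put $a_i=C_3\sqrt{\log(T_i/T_{i-r})}$ for a large constant $C_3$. Call a level $i\ge r$ \emph{active} if $\psi_{\vc y}(a_i)>u_{i-r}$ for some $\vc y$ with $|\vc y|\le C_3T_i$. We claim that
\begin{equation}\label{inactive}
\text{if $i$ is not active, then }C_2s(T_i+2)>u_i\text{ and }T_{i+1}\le64RT_i.
\end{equation}
Indeed, (b) then holds at $t=T_i+2$, so (a) fails there and $D(t,0)>u_i/C_2$. Suppose $C_2s(32Rt)\le u_{i+1}$. Since $i$ is not active, Lemma \ref{step}(ii) applies to $(T_{i-r},u_{i-r})$ with $k=32R$ and $L=R^{r+1}$. It gives $D(t,0)\le u_i/C_2$, a contradiction. So $T_{i+1}<32Rt$, which proves \eqref{inactive}.

Let $k$ be a large integer, and let $a$ be large depending on $k$. Suppose that $i$ is active with $a_i\le a$, as witnessed by $\vc y$. By \eqref{extrap}, $\psi_{\vc y}(63a)\ge31v$ for $v=\max(u_{i-r},D(\vc y))$. Theorem \ref{growth} with $M=R^{(k+1)r}$ yields
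\[
T_{i+kr}\le T_ie^{Ca^2},
\]
where $C$ does not depend on $k$. Hence some $j\in\{i+r,i+2r,\dots,i+kr\}$ has $\log(T_j/T_{j-r})\le Ca^2/k$. Let $j'\ge j$ be the next active level, if there is one. By \eqref{inactive},
\[
a_{j'}^2\le C_3^2\big(Ca^2/k+r\log(64R)\big)\le a^2.
\]
So the argument can be repeated from $j'$ with the same $a$. Choose $a$ large enough for the first active level, if any. We conclude that the ratios $T_{i+1}/T_i$ are bounded, and therefore so are the $a_i$.

It follows that $s(T_i)\asymp u_i$, using \eqref{markov} at active levels and \eqref{inactive} at the others. This proves the first inequality in (S1).

\smallskip\noindent\emph{Step 2: geometry.}
We claim that for some $C_4$, every pair with $T$ large and $u\ge C_4s(T)$ is regular. Fix $A\ge100d$ such that $s(T/A)\le s(T)/R$ for large $T$, and use induction on $T$. On a bounded range of $T$, the claim holds for large $C_4$. Beyond that range, apply Lemma \ref{step}(iii) to $(T/A,u/R)$. Its hypothesis \eqref{nohub} follows from \eqref{markov} when $C_4$ is large.

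In the same way, Lemma \ref{step}(i) gives $w(2T,Ru)\le Cw(T,u)$ for $u\ge C_4s(T)$. Iterating, $w(2^jT,R^ju)\le C^jw(T,u)$. Hence there is $\gamma\in(0,1]$ such that
\begin{equation}\label{costgrow}
D(\vc y)\ge cu\big(\|\vc y\|/w(T,u)\big)^\gamma-Cu\qquad\text{if }|\vc y|\le2T,\ u\ge C_4s(T).
\end{equation}
With $w(T)=w(T,C_4s(T))/R$, we obtain (S2) and the last inequality in (S1).

\smallskip\noindent\emph{Step 3: exponential moments.}
Let $\mathsf H(T,u)$ be the statement that $\E e^{G(\vc y)/u}\le e$ whenever $|\vc y|\le T$. It implies $\psi_{\vc y}(2a)\le5ua^2$ for $a\ge1$. By \eqref{interp}, it therefore implies
\begin{equation}\label{exptail}
\P\big(G(\vc y)>10ux-D(\vc y)/4\big)\le e^{-x}\qquad(x\ge1,\ |\vc y|\le T).
\end{equation}
We claim that if $u\ge C_4s(T)$ and $\mathsf H(T,u)$ holds, then
\begin{equation}\label{cg}
\E e^{G(\vc y)/20u}\le C^n\qquad\text{whenever }|\vc y|\le nT.
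\end{equation}
Cut the time interval into at most $3n$ blocks of duration at most $T/2$, and classify paths by the cells they occupy at the cuts. A cell contains at most $(2T+1)^d\le e^{Cu}$ points at a given time. So the mass of a class is at most the product, over the blocks, of $e^{Cu}$ times the maximum of $e^G$ between the two cells at the two cutting times. These maxima are independent.

Let $m=1/(20u)\le1$. By subadditivity of $z\mapsto z^m$ and Lemma \ref{cells}, each block contributes to $\E e^{mG(\vc y)}$ a factor of at most $C\sum_{\vc z}\E e^{mG(\vc z)}$. Here $\vc z$ ranges over the points of $\Lambda+2\vc p$ at one time, which is at most $T$. By \eqref{exptail}, the sum is at most $C\sum_{\vc z}e^{-mD(\vc z)/4}$, and this is bounded by \eqref{costgrow}. This proves \eqref{cg}.

Now we show by induction that $\mathsf H(T,Ks(T))$ holds for all large $T$, for a large constant $K$. It holds on any bounded range of $T$ if $K$ is large. Let $u=Ks(T)$, and let $A$ be as in Step 2, so that $\mathsf H(T/A,u/40)$ holds by induction. By \eqref{cg}, $\E e^{2G(\vc y)/u}\le C$ for $|\vc y|\le T$, with $C$ independent of $K$. Cauchy--Schwarz and Proposition \ref{apriori}(a) give
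\[
\E e^{G(\vc y)/u}\le e^{1/2}+(2C/K)^{1/2}\le e.
\]
To obtain (S3), apply \eqref{exptail} at scale $2T$ together with Lemma \ref{cells}, and sum over cells using \eqref{costgrow}.

\smallskip\noindent\emph{Step 4: sublinearity.}
If $|\vc y|\le nT$ and $a\ge1$, then \eqref{cg} gives $\psi_{\vc y}(a\sqrt n)\le Cna^2s(T)$. By convexity, $\psi_{\vc y}(a)\le C\sqrt n\,a^2s(T)$. Fix an integer $k$ with $16k^{-2/5}\le1/2$. For even $t\in[2T,nT]$, Lemma \ref{step}(ii) now applies with $u=Cn^{3/5}s(T)$ and $L=2kn$. Hence
\[
s(nT)\le Cn^{3/5}s(T)+16s(knT)/k.
\]
Iterate this inequality. The remainder tends to zero by Proposition \ref{apriori}(b), and so $s(nT)\le Cn^{3/5}s(T)$. This completes (S1).

\smallskip\noindent\emph{Step 5: upward deviations.}
We have $s(T_i)\asymp R^i$ and $(64R)^{3/5}<R$. By Step 4 and \eqref{inactive}, the number of consecutive inactive levels is therefore bounded. Given a large $T$, choose an active level with $C_3T_i\le T/2$ and $u_i\ge cs(T)$. By \eqref{extrap}, some $\vc y$ with $|\vc y|\le T/2$ has $\P(G(\vc y)\ge2s(T))\ge c$. Follow $\vc y$ by its mirror image and then by $(T-2|\vc y|,0)$. The last part has value at least $-2s(T)$ with probability at least $1/2$. This proves (S4).
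\end{proof}

\section{A priori bounds}\label{sec4}

\begin{proof}[Proof of Proposition \ref{apriori}]
(a) We treat the first choice of $U_L$; the other is the same with time reversed. Let $\vc z$ be a point selected at a bounded stopping time, using the weights up to that time. Then $\E G(\vc z)\le0$. Indeed, we may concatenate independent copies of the rule and apply the law of large numbers, while Gaussian concentration gives $U_n=o(n)$ almost surely.

Now stop at the first point with $G\ge x$, or at $(L,0)$ if there is none by time $L$. This gives $x\P(U_L\ge x)\le D(L,0)$, which is the first bound.

Let $s=s((n+1)L)$ and $q=\P(U_L\ge10s)$. Make $n$ independent trials of this event, starting from the points $(jL,0)$, $1\le j\le n$. The index $j$ of the last success is determined by the weights after time $jL$. So $G(jL,0)\ge-2s$ with conditional probability at least $1/2$. Hence
\[
\tfrac12\big(1-(1-q)^n\big)\le\P(U_{(n+1)L}\ge8s)\le\tfrac18,
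\]
and so $q\le1/n$.

(b) For $0<m\le1$, we have $\E(Z_{nt}e^{-pnt})^m\le(\sum_y\E e^{mG(t,y)})^n$. Letting $n\to\infty$ and using Jensen's inequality gives
\begin{equation}\label{sub}
\sum_y\E e^{mG(t,y)}\ge1.
\end{equation}
Gaussian concentration gives $\E e^{mG}\le e^{m\E G+m^2\beta^2t/2}$. Optimizing over $m$, we find $\min_yD(t,y)\le C\sqrt{t\log(t+1)}$. Since $D(2t,0)\le2D(t,y)$, the upper bound on $s$ follows.

Let $m$ be the infimum of the $m'>0$ for which $\E e^{m'G(\vc y)}>1$ for some $\vc y$. We have $\E e^{G(t,0)}=e^{t(\beta^2/2-p)}P(\sigma_t=0)$, which exceeds $1$ for large even $t$ because $\beta>\beta_{\rm c}$. So $m<1$. For every $m'>m$, Cram\'er's theorem and superadditivity provide, for all large $x$, a point $\vc y_x$ with
\begin{equation}\label{cramer}
|\vc y_x|\le C(m')x,\qquad\P(G(\vc y_x)\ge x)\ge e^{-m'x}.
\end{equation}

We claim that $m=0$. Suppose not. Then $\E e^{mG(\vc y)}\le1$ for all $\vc y$. Restarting at first hitting points gives
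\[
\P(U_L\ge x)^n\le\P(U_{nL}\ge nx)\le(CnL)^{d+1}e^{-mnx},
\]
and so $\P(U_L\ge x)\le e^{-mx}$ for all $L$ and $x$.

Let $L$ be large, $x=(d+2)m^{-1}\log L$, and $k=|\vc y_x|$. Fix a real $h$, and let $N_t$ be the number of $y$ with $G(t,y)\ge h$. Among these points, at least $N_t/(4k+1)^d$ have disjoint forward cones of duration $k$. For $t\le L$, we have $e^{-m'x}N_t\le1$. So given the weights up to time $t$, \eqref{cramer} shows that $U_{t+k}\ge h+x$ with probability at least $\frac12e^{-m'x}N_t(4k+1)^{-d}$. At most $k$ of the events $\{U_t<h+x\le U_{t+k}\}$ can occur. Treating separately the event $\{U_t\ge h+x\}$, we get
\[
\sum_{t=1}^L\E N_t\le\big(2k(4k+1)^de^{m'x}+L(2L+1)^d\big)e^{-m(h+x)}\le L^\eps e^{-mh}.
\]
The last step holds for any given $\eps>0$, uniformly in $h$, if $m'$ is close to $m$ and $L$ is large. Trivially, the sum is also at most $CL^{d+1}$. Integrate the smaller of the two bounds against $e^{(m-\eps)h}\,\mathrm dh$, and use \eqref{sub}:
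\[
L\le\sum_{t=1}^L\sum_y\E e^{(m-\eps)G(t,y)}\le C(\eps)L^{\eps+\eps(d+1)/m}.
\]
This is false for small $\eps$ and large $L$. Hence $m=0$.

Finally, suppose $s(T)\le K\log T$ for arbitrarily large $T$. By (a), $\P(U_{\sqrt T}\ge10K\log T)\le CT^{-1/2}$. By \eqref{cramer} with $m'=1/(30K)$, the same probability is at least $T^{-1/3}$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{growth}}\label{sec5}

We begin with a deterministic lemma. It says that a bounded sequence has few positions at which it looks like a step on many scales. Given $h(0),\dots,h(n)$ with $n\ge2^J$, define for $0\le t<2^J$ and $0\le j\le J$
\[
a_j(t)=\max_{t-2^j<i\le t}h(i),\qquad b_j(t)=\max_{t<i\le t+2^j}h(i),
\]
with $i$ restricted to $\{0,\dots,n\}$. Given $\eta>0$, call $t$ \emph{marked} if $|a_j(t)-b_j(t)|\ge\eta$ for at least $J/2$ indices $j<J$.

\begin{lemma}\label{envelope}
If $|h|\le M_1\eta$ for an integer $M_1$, then at most $2^{J/2}(2J+4)^{4M_1+2}$ positions are marked.
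\end{lemma}

\begin{proof}
The \emph{type} of $t$ is the pair of sequences $A_j=\lfloor a_j(t)/\eta\rfloor$ and $B_j=\lfloor b_j(t)/\eta\rfloor$. Both are nondecreasing, so there are at most $(J+2)^{4M_1+2}$ types. Fix the type of a marked position. Call $j<J$ \emph{free} if $A_j=B_j$ or $(A_j,B_j)\ne(A_{j+1},B_{j+1})$. At most $J/2+4M_1$ indices are free.

Suppose $t<t'$ both have this type, and $2^j\le t'-t<2^{j+1}$. Then $a_j(t')\le b_{j+1}(t)$ and $b_j(t)\le a_{j+1}(t')$. So $A_j\le B_{j+1}$ and $B_j\le A_{j+1}$, which forces $j$ to be free.

Now consider a set of positions of this type with diameter less than $2^{j+1}$. If $j$ is not free, its diameter is less than $2^j$. In any case it is a union of two sets of diameter less than $2^j$. By induction, at most $2^{J/2+4M_1}$ positions have this type.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
Put $T=|\vc y|$ and $L^*=Te^{100a^2}$, and suppose that $s(L^*)\le Mv$. We derive a contradiction as $a\to\infty$ with $M$ fixed. All asymptotic statements are uniform in $\vc y$ and $v$. By Proposition \ref{apriori}(b), $\log L^*=o(v)$, and in particular $a^2=o(v)$. Put $S=8a^2$ and $J=\lceil10S\rceil$.

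\smallskip\noindent\emph{Step 1: a long polymer.}
Let $\vc Y_k=(2^JT,0)+k\vc y$. We have $\E G(\vc Y_0)\ge-Mv$ and $\E G(\vc Y_M)\le0$. So for some $1\le k\le M$, the point $\vc Y=\vc Y_k$ satisfies
\begin{equation}\label{endpoint}
\E G(\vc Y)-\E G(\vc Y-\vc y)\le v,\qquad D(\vc Y)\le2Mv.
\end{equation}
In this proof, $L=|\vc Y|$, $F=G(\vc Y)$, and $\mu_g$ is the polymer measure on paths from $0$ to $\vc Y$. Let $U$ be the maximum of $G(\vc z)$ and $G(\vc z,\vc Y)$ over $0\le|\vc z|\le L$. By Proposition \ref{apriori}(a),
\begin{equation}\label{Utail}
\P(U>10Mv)\le2e^{-3S}.
\end{equation}

For a path $\sigma$, put $h(i)=G(\sigma_{iT})$. With $\mu_g$-probability $1-o(1)$, for all $i$,
\begin{equation}\label{hform}
h(i)=F-G(\sigma_{iT},\vc Y)+O(\log L).
\end{equation}
Take $\eta=v/50$ and $M_1=3000M$. Let $\mathcal A_t(g)$ be the $\mu_g$-probability that $|h|\le M_1\eta$ and $t$ is marked. We will show that
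\begin{equation}\label{goal}
\E\mathcal A_t\ge c(M)e^{-2S}\qquad\text{for every }0\le t<2^J.
\end{equation}
Summing over $t$ and using Lemma \ref{envelope} then gives $c(M)2^{J/2}e^{-2S}\le(2J+4)^{4M_1+2}$. This is false for large $a$, because $2^{J/2}\ge e^{3S}$.

\smallskip\noindent\emph{Step 2: planting a deviation.}
Fix $t$, and call $(tT,(t+1)T]$ the \emph{window}. Condition on the weights outside the window, and let $\psi$ be the conditional quantile function of $F$. The sum
\[
\sum_{|\vc z|=tT}e^{G(\vc z)+G(\vc z+\vc y,\vc Y)}
\]
does not involve the window, and has the law of $e^{G(\vc Y-\vc y)}$. Let $e^{F_0}$ be its largest term, attained at $\vc z$. The variable $W=F-F_0-G(\vc z,\vc z+\vc y)$ is nonnegative. By \eqref{endpoint}, $\E W\le2v+d\log(2L+1)\le3v$.

We have $\psi(a)\ge F_0+31v$. Also, $\psi(0)$ is at most the conditional mean of $F$, which is at most $F_0$ plus the conditional mean of $W$. By Markov's inequality and \eqref{endpoint}, with probability at least $0.8$,
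\begin{equation}\label{outside}
\psi(a)-\psi(0)\ge v,\qquad\psi(0)\ge-40Mv.
\end{equation}
Assume \eqref{outside} from now on. Adding a constant to all weights in the window shifts $F$ linearly, so $\psi$ is a bijection of $\mathbb R$. Thus $\xi=\psi^{-1}(F)$ is conditionally standard normal. Let $\Q$ be the law of the window whose density $\varphi(F)$ is proportional to $\exp(4a\max(\xi,a))$.

The function $\varphi$ is nondecreasing. By convexity of $\psi$ and \eqref{outside}, $\log\varphi$ is Lipschitz with constant $m=4a^2/v=o(1)$. Note that $S/m=2v$. Under $\Q$, the variable $\xi-4a$ is asymptotically standard normal. So with high probability, meaning $\Q$-probability $1-o(1)$,
\begin{equation}\label{dens}
0.9S\le\log\varphi(F)\le1.1S,\qquad F\ge-40Mv.
\end{equation}

\smallskip\noindent\emph{Step 3: the two ends of the window.}
Realize each weight $g(i,x)$ in the window as the increment of a Brownian motion $B_x$ over $[i-1,i]$. For $r$ in the window, let $\mathsf M_r$ and $\widetilde{\mathsf M}_r$ be the conditional expectations under $\P$ of $\varphi(F)$, given the increments before and after time $r$, respectively. By the Clark--Ocone and Girsanov formulas,
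\[
\log\mathsf M_r=\int^r\nu\cdot\mathrm d\widehat B+\frac12\int^r|\nu|^2,\qquad\widehat B=B-\int\nu,
\]
where $\widehat B$ is a Brownian motion under $\Q$. The drift $\nu_x(r)$ is the conditional $\Q$-expectation of $\partial\log\varphi(F)/\partial g(\lceil r\rceil,x)$. Hence $\nu_x\ge0$ and $\sum_x\nu_x\le\beta m$. The same holds for $\widetilde{\mathsf M}$ in reverse time.

Let $\tau_1$ and $\tau_2$ be the first times at which $\log\mathsf M$ reaches $0.5S$ and $0.6S$. Let $\tilde\tau$ be the last time at which $\log\widetilde{\mathsf M}$ equals $0.7S$. All three exist on the event \eqref{dens}. By the strong Markov property and Doob's inequality, $\P(\tau_1\le\tilde\tau)\le e^{-1.2S}$. So by \eqref{dens}, $\tilde\tau<\tau_1$ with high probability.

Call the integer times of the window up to $\lfloor\tilde\tau\rfloor$ its \emph{first part}, and those after $\lceil\tau_2\rceil$ its \emph{last part}. Since the drifts are bounded, with high probability $\log\mathsf M_{\lceil\tau_2\rceil}\le0.61S$ and $\log\widetilde{\mathsf M}_{\lfloor\tilde\tau\rfloor}\le0.71S$.

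Sample $\sigma$ from $\mu_g$. Let $F'$ and $F''$ be the values of the paths that avoid $\sigma$ throughout the first part and throughout the last part, respectively. We claim that with high probability,
\begin{equation}\label{protect}
\max(F',F'')\le F-0.36v.
\end{equation}
Condition on the increments up to time $\lceil\tau_2\rceil$, on $\sigma$, and on the weights along $\sigma$. The remaining weights have density proportional to $\varphi(F)e^{-F}$, which is nonincreasing because $m\le1$. The variable $\varphi(F'')$ is nondecreasing in these weights. It does not involve the weights on $\sigma$ in the last part, and it is at most $\varphi(F)$. By Harris's inequality, its conditional mean is at most $\mathsf M_{\lceil\tau_2\rceil}$.

So $\log\varphi(F'')\le0.62S$ with high probability. Reversing time gives $\log\varphi(F')\le0.72S$. Now \eqref{dens} and the Lipschitz bound give \eqref{protect}.

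\smallskip\noindent\emph{Step 4: lowering the middle.}
For $\theta\in[-1,1]$, let $g^\theta$ be the environment obtained from $B-\theta\int\nu\mathbf 1_{(\tau_1,\tau_2]}$. It is affine and nonincreasing in $\theta$. When $\tilde\tau<\tau_1$, it agrees with $g$ in the first and last parts. Put
\[
\nu^\theta=\nu\,(1-\theta\mathbf 1_{(\tau_1,\tau_2]}),\qquad\Lambda_\theta=\int\nu^\theta\cdot\mathrm d\widehat B+\frac12\int|\nu^\theta|^2.
\]
By Girsanov's theorem, for every nonnegative $\Phi$, and conditionally on the outside weights,
\begin{equation}\label{girsanov}
\E_\Q[\Phi(g^\theta)e^{-\Lambda_\theta}]=\E\,\Phi(g).
\end{equation}
Let $V=\int_{\tau_1}^{\tau_2}|\nu|^2$. When $\tau_2$ exists, $\int_{\tau_1}^{\tau_2}\nu\cdot\mathrm d\widehat B=0.1S-V/2$, and so
\[
\Lambda_\theta=\log\varphi(F)-0.1\theta S-\tfrac12\theta(1-\theta)V.
\]
The variable $\exp(-\frac12\int_{\tau_1}^{\tau_2}\nu\cdot\mathrm d\widehat B-V/8)$ has mean one, which gives $V\le S/2$ with high probability. Hence with high probability, $\Lambda_\theta\le2S$ for all $\theta\in[-1,1]$.

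Let $\Theta$ consist of $-1$, $0$, and the numbers $2^{-j}\in[1/(1000M),1]$. From now on, let $\Q$ also average over the outside weights, conditioned on \eqref{outside}. Then \eqref{girsanov} gives
\begin{equation}\label{transfer}
\E_\Q[\Phi(g^\theta);\Lambda_\theta\le2S]\le2e^{2S}\,\E\,\Phi(g).
\end{equation}
By \eqref{Utail}, with high probability $U(g^\theta)\le10Mv$ for all $\theta\in\Theta$.

Consider the loss $\Delta(\theta)=F(g)-F(g^\theta)$, a concave function vanishing at $0$. Take $\Phi=\varphi(F)$ and $\theta=1$ in \eqref{girsanov}. By Markov's inequality, with high probability $\varphi(F(g^1))\le e^{-0.09S}\varphi(F(g))$, and therefore $\Delta(1)\ge0.18v$. On the other hand, for $\theta\geq0$ concavity gives
\[
\Delta(\theta)\le\theta\big(F(g^{-1})-F(g)\big)\le50Mv\theta.
\]
Let $\theta$ be the least power of $1/2$ with $\Delta(\theta)\ge0.05v$. Then $\theta\in\Theta$, and since $\Delta(\theta)\le2\Delta(\theta/2)$,
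\begin{equation}\label{loss}
0.05v\le\Delta(\theta)\le0.1v.
\end{equation}

\smallskip\noindent\emph{Step 5: recognizing the window.}
Sample $\sigma\sim\mu_g$ and $\sigma'\sim\mu_{g^\theta}$ independently. We have $g^\theta\le g$. So by \eqref{protect} and \eqref{loss}, with high probability $\sigma'$ meets $\sigma$ in both the first part and the last part.

On such pairs, exchange the portions of the two paths before their first meeting in the window, and also the portions after their last meeting in the window. The two environments agree at those times, so this involution preserves the product of the masses. Consequently, with high probability, $\mu_g$ and $\mu_{g^\theta}$ can be coupled so that with probability $1-o(1)$ the two paths agree at all times up to $tT$ and at all times from $(t+1)T$ on.

Let $h$ and $h'$ be the corresponding sequences, each computed in its own environment. By \eqref{hform},
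\[
h'(i)=h(i)\quad(i\le t),\qquad h'(i)=h(i)-\Delta(\theta)+o(v)\quad(i>t).
\]
Since $\Delta(\theta)\ge2.5\eta$, for each $j$ we have $|a_j(t)-b_j(t)|\ge\eta$ for at least one of the two sequences. So $t$ is marked for $h$ or for $h'$. Both sequences are bounded by $60Mv=M_1\eta$, by \eqref{hform}, \eqref{dens}, \eqref{loss} and the bound on $U$.

Thus with high probability, $\mathcal A_t(g)+\mathcal A_t(g^\theta)\ge1-o(1)$. It follows that
\[
\sum_{\theta\in\Theta}\E_\Q[\mathcal A_t(g^\theta);\Lambda_\theta\le2S]\ge\frac12.
\]
Since $|\Theta|$ depends only on $M$, \eqref{transfer} gives \eqref{goal}. This completes the proof.
\end{proof}

\end{document}
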